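\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\GG}{\mathbf G}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Distance-transitive graphs]{All but finitely many primitive distance-transitive graphs are known}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A graph is distance-transitive if, for each $i$, its automorphism group is transitive on the ordered pairs of vertices at distance $i$. The classification of the finite primitive distance-transitive graphs has been reduced to almost simple groups of Lie type, and for these it is unfinished. We complete it up to finitely many graphs: every sufficiently large primitive distance-transitive graph of diameter at least three lies in one of the known infinite families. The main step is a more general theorem. It assumes transitivity only at distances one and two, together with a bound on the permutation rank, and shows that the vertex stabiliser is parabolic.
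\end{abstract}

\maketitle

\section{Introduction}\label{intro}

One purpose of the structure theory of finite permutation groups is to turn questions about symmetric graphs into questions about simple groups. The theory of Cartesian decompositions developed by Baddeley, Praeger and Schneider~\cite{recog,intrans} deals with the product actions that arise in such reductions. A model for arguments of this kind is the theorem of Praeger, Saxl and Yokoyama~\cite{psy} on distance-transitive graphs. It says that a primitive distance-transitive graph of diameter at least~$3$ is a Hamming graph unless its group is affine or almost simple. In the language of~\cite{intrans}, what is left is the case of an abelian or a simple plinth.

The affine groups have since been dealt with, as have the alternating, sporadic and linear groups; see the survey~\cite{vb}. For the other groups of Lie type there are many partial results, but the classification is still incomplete~\cite[Section~2]{hua}. The main result of this paper is that no infinite family is missing.

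\begin{theorem}\label{thA}
There is an absolute constant $N$ such that every finite primitive distance-transitive graph with diameter at least $3$ and more than $N$ vertices is one of the following:
\begin{enumerate}
\item[(i)] a cycle of prime length;
\item[(ii)] a Hamming graph, or a halved, folded, or folded halved cube;
\item[(iii)] a bilinear, alternating or Hermitian forms graph, or an affine $E_6$ graph;
\item[(iv)] a Johnson graph, a folded Johnson graph, or an Odd graph;
\item[(v)] a Grassmann graph, a dual polar graph, a half dual polar graph, or a graph $E_{7,7}(q)$;
\item[(vi)] the collinearity graph of a generalised hexagon or octagon associated with $G_2(q)$, ${}^3D_4(q)$ or ${}^2F_4(q)$, or of its dual;
\item[(vii)] the line graph of the incidence graph of the generalised polygon associated with $\PSL_3(q)$, $\Sp_4(2^f)$ or $G_2(3^f)$.
\end{enumerate}
\end{theorem}

These graphs are described in~\cite{bcn}. The primitive distance-transitive graphs of diameter~$2$ are known from the classification of the primitive groups of rank~$3$. Hence only finitely many primitive distance-transitive graphs can remain to be found. The imprimitive graphs arising from those in Theorem~\ref{thA} are determined in~\cite{ah}. We do not compute $N$, so the theorem does not decide whether the known list of sporadic examples is complete.

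Theorem~\ref{thA} is deduced from Theorem~\ref{main}, whose hypotheses are much weaker than distance-transitivity. Its proof has two parts. For most non-parabolic actions we show that a point stabiliser has too many double cosets. For the others we show that an invariant graph either has diameter at most~$2$, or has too many orbits on pairs of vertices at distance at most~$2$.

Much of the earlier work on groups of Lie type starts from the fact that the permutation character is multiplicity-free. This is the approach of Inglis, Liebeck and Saxl~\cite{ils}, and of Inglis's thesis~\cite{inglis} on classical groups. The survey~\cite{vb} describes further work on classical groups by van Bon, Inglis and Saxl, and on exceptional groups by Cohen, Lawther, Liebeck and Saxl. That work excludes many individual families of actions, often for all field sizes, and so it overlaps with the distance-transitive case of Theorem~\ref{main}. Our proof does not rely on it, and uses no character theory. That a primitive action of bounded rank is parabolic, when the Lie rank is fixed and the field is large, goes back to Seitz~\cite{seitz}. We need a quantitative version, which is Proposition~\ref{bounded}.

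The paper is organised as follows. Section~\ref{known} collects the published results on distance-transitive graphs that we use, and Theorem~\ref{main} is stated in Section~\ref{mainsec}. Parabolic actions are treated in Section~\ref{parsec}. In Sections~\ref{bdsec} and~\ref{largesec} we count double cosets, first in bounded Lie rank and then in classical groups of large dimension. The actions that survive these counts are eliminated in Section~\ref{subsec}. The proofs are assembled in Section~\ref{proofsec}.

Theorem~\ref{thA} depends on the classification of finite simple groups, through the results quoted in Section~\ref{known} and in Lemma~\ref{list}.

Graphs are finite, simple and connected. If $\Gamma$ is a graph, then $\Gamma_i$ is the set of ordered pairs of vertices at distance $i$. An \emph{orbital} of a transitive group $G$ on $\Omega$ is an orbit on $\Omega\times\Omega$, and the \emph{rank} $\rk(G)$ is the number of orbitals. The \emph{Lie rank} of a group of Lie type is the rank of the corresponding algebraic group. Logarithms are to base~$2$.

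\section{Distance-transitive graphs and their groups}\label{known}

A group $G\leq\Aut\Gamma$ is \emph{distance-transitive} if it is transitive on each non-empty $\Gamma_i$. It is \emph{$2$-distance-transitive} if it is transitive on each of $\Gamma_0$, $\Gamma_1$ and $\Gamma_2$. A distance-transitive graph is \emph{primitive} if its automorphism group is primitive on vertices.

\begin{theorem}\label{reduction}
Let $G$ be a vertex-primitive, distance-transitive group of automorphisms of a graph $\Gamma$ of diameter at least $3$.
\begin{enumerate}
\item[(a)] Either $\Gamma$ is a Hamming graph, or $G$ is affine, or $G$ is almost simple \textup{\cite{psy}}.
\item[(b)] If $G$ is affine then, with finitely many exceptions, $\Gamma$ is as in parts \textup{(i)--(iii)} of Theorem~\textup{\ref{thA}} \textup{(}see \textup{\cite{vb}} and the references there\textup{)}.
\item[(c)] If $G$ has alternating socle then, with finitely many exceptions, $\Gamma$ is as in part \textup{(iv)} of Theorem~\textup{\ref{thA}} \textup{\cite{ivanov,lps}}.
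\item[(d)] If $G$ has socle $\PSL_n(q)$ then, with finitely many exceptions, $\Gamma$ is a Grassmann graph or the line graph of the incidence graph of a Desarguesian projective plane \textup{\cite{vbc}}.
\end{enumerate}
\end{theorem}

A distance-transitive group on a graph of diameter $d$ has rank $d+1$. The next result shows that this number is small.

\begin{theorem}[Pyber~\cite{pyber}]\label{diam}
A distance-regular graph with $v$ vertices and valency at least $3$ has diameter at most $5\log v$.
\end{theorem}

\section{Primitive groups of small rank}\label{mainsec}

The following notation is used in Sections~\ref{mainsec}--\ref{subsec}. Let $G$ be an almost simple, primitive permutation group on a set $\Omega$ of size $v$. Its socle $T$ is a group of Lie type over a field of order $q$ and characteristic $p$. Fix $\omega\in\Omega$ and put $H=G_\omega$. We call the action \emph{parabolic} if $T_\omega$ is a parabolic subgroup of $T$. In that case the points of $\Omega$ are the residues of some fixed type in the building of $T$. The \emph{collinearity graph} joins two distinct residues when they contain adjacent chambers.

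\begin{theorem}\label{main}
There is an absolute constant $N_0$ with the following property. Suppose that $v>N_0$, that $T$ is not a linear group $\PSL_n(q)$, and that
\begin{equation}\label{small}
\rk(G)\leq 2^{\frac1{100}\sqrt{\log v}}.
\end{equation}
Let $\Gamma$ be a graph on $\Omega$, of diameter at least $3$, on which $G$ is $2$-distance-transitive. Then the following hold.
\begin{enumerate}
\item[(i)] The action of $G$ is parabolic.
\item[(ii)] $\Gamma$ is the collinearity graph.
\item[(iii)] If $G$ is distance-transitive, then $\Gamma$ is as in parts \textup{(v)--(vii)} of Theorem~\textup{\ref{thA}}.
\end{enumerate}
\end{theorem}

\begin{example}
Some bound on the rank is needed. For primes $p\equiv\pm1\pmod{16}$, the group $\PSL_2(p)$ acts primitively and $4$-arc-transitively on a cubic graph, with vertex stabiliser $\mathsf S_4$. These actions are $2$-distance-transitive and are not parabolic. The condition on the diameter is also needed, since $\Omega^\pm_{2m}(2)$ has rank~$3$ on non-singular vectors for $m\geq4$.
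\end{example}

The rank of $T$ is the number of $(T_\omega,T_\omega)$-double cosets in $T$, and each $G$-orbital is a union of at most $|G:T|$ orbitals of $T$. Therefore
\begin{equation}\label{trivial}
\rk(T)\geq\frac{|T|}{|T_\omega|^2}
\qquad\text{and}\qquad
\rk(G)\geq\frac{\rk(T)}{|\Out T|}.
\end{equation}

\section{Parabolic actions}\label{parsec}

The distance-transitive graphs arising from parabolic actions are described in \cite[Chapter~10]{bcn}. We give a short proof of what we need, allowing for graph automorphisms and for an arbitrary choice of adjacency.

Let $B$ be a Borel subgroup of $T$, and let $(W,S)$ be the Coxeter system of the associated BN-pair, with length function $l$. Suppose that $T_\omega=P=BW_JB$, where $J\subset S$. The group $G$ induces a group $A$ of symmetries of the Coxeter diagram, and $A$ preserves $J$. Moreover $A$ is transitive on $S\setminus J$, for otherwise $H$ would normalise a parabolic subgroup strictly between $P$ and $T$.

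Identify $\Omega$ with the set of cosets $gP$. For a $G$-orbital $\Delta$, put
\[
D(\Delta)=\{w\in W\mid (P,wP)\in\Delta\}.
\]
This set is the union of the $A$-images of one $(W_J,W_J)$-double coset. Collinearity is a single $G$-orbital $R$, and $D(R)=W_J(S\setminus J)W_J$. For $w\in W$ and $s\in S$ we have
\begin{equation}\label{bruhat}
BwB\cdot BsB=
\begin{cases}
BwsB&\text{if }l(ws)>l(w),\\
BwsB\cup BwB&\text{otherwise.}
\end{cases}
\end{equation}

\begin{proposition}\label{collinear}
Suppose that the action is parabolic, and that $G$ is $2$-distance-transitive on a graph $\Gamma$ on $\Omega$ of diameter at least $3$. Then $\Gamma_1=R$.
\end{proposition}

\begin{proof}
Put $D=D(\Gamma_1)$, so that $D=D^{-1}$. If $u,u'\in D$ and $BwB\subseteq BuB\cdot Bu'B$, then $P$ and $wP$ are at distance at most~$2$.

A reduced word for a shortest element $u$ of $D$ begins with some $s\in S\setminus J$. By~\eqref{bruhat},
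\[
BuB\cdot Bu^{-1}B\supseteq BsB\cdot BsB\supseteq BsB.
\]
Hence $R$ is either $\Gamma_1$ or $\Gamma_2$.

Let $w$ be a longest element of $D$. We have $s\leq u$ in the Bruhat order. By the lifting property, every element of $W_JsW_J$ lies below some element of $W_JuW_J$. So every element of $D(R)$ has length at most $l(w)$. It therefore suffices to find an element of $D(\Gamma_2)$ that is longer than $w$.

Any two chambers of a thick spherical building have a common opposite \cite[3.30]{tits}. Since $\Gamma$ has diameter at least~$3$, it follows that $w$ is not the longest element of $W$. Thus $l(wt)>l(w)$ for some $t\in S$, and $t\notin J$ by the choice of $w$. As $A$ is transitive on $S\setminus J$, some $u'\in D$ has a reduced word beginning with $t$.

Multiply $BwB$ by the letters of this word in turn, keeping at each step the longest double coset provided by~\eqref{bruhat}. We obtain $Bw'B\subseteq BwB\cdot Bu'B$ with $w'>w$. Then $w'\notin W_J\cup D$, and so $w'\in D(\Gamma_2)$, as required.
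\end{proof}

\begin{proposition}\label{parlist}
Suppose in addition that $G$ is distance-transitive and that $T$ is not linear. Then $\Gamma$ is as in parts \textup{(v)--(vii)} of Theorem~\textup{\ref{thA}}.
\end{proposition}

\begin{proof}
As $\Gamma$ is not complete, $|S|\geq2$. Suppose that $|S|=2$. If $|J|=1$, then $\Gamma$ is the collinearity graph of a generalised polygon. Quadrangles give diameter~$2$, so part~(vi) holds. If $J=\emptyset$, then $A\neq1$. In this case $T$ is $\Sp_4(2^f)$ or $G_2(3^f)$, and part~(vii) holds.

Now let $|S|\geq3$. Take the reflection representation of $W$, with simple roots $\alpha_s$ of unit length, so that $A$ acts by isometries. Define $\lambda$ by $(\lambda,\alpha_s)=0$ for $s\in J$ and $(\lambda,\alpha_s)=1$ for $s\notin J$. For $u,u'\in W$, the number $\|u\lambda-u'\lambda\|$ depends only on the $G$-orbital containing $(uP,u'P)$. It equals $2$ for adjacent vertices. Let
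\[
\Sigma=\{u\alpha_s\mid u\in W_J,\ s\notin J\}.
\]
The vectors $\lambda-2\beta$, for $\beta\in\Sigma$, correspond to neighbours of $P$. If two distinct members of $\Sigma$ make an angle other than $60^\circ$, then the corresponding vertices are at distance~$2$. Since $\Gamma_2$ is a single orbital,
\begin{equation}\label{angles}
\text{at most one angle other than $60^\circ$ occurs between distinct members of $\Sigma$.}
\end{equation}
We apply this to each type. Coordinates for roots are given up to a common scalar.

\emph{Types $B_m$ and $D_m$.} Suppose first that $|S\setminus J|\leq2$. Up to a diagram symmetry, $\Omega$ consists of totally singular $r$-spaces of a polar space of rank $m$. If $r=1$, then $\Gamma$ has diameter~$2$. If $r=m$, then $\Gamma$ is a dual polar or half dual polar graph. If $1<r<m$, then $\Sigma=\{e_i\pm e_k\mid i\leq r<k\}$. Here $e_1+e_m$ makes an angle of $90^\circ$ with $e_1-e_m$, and of $120^\circ$ with $e_2-e_m$. This contradicts~\eqref{angles}.

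\emph{Type $D_4$ with $|S\setminus J|=3$, and type $E_6$ with $|S\setminus J|=2$.} Distinct nodes $s,s'\notin J$ are non-adjacent, which gives an angle of $90^\circ$. Add the simple roots on the path from $s$ to $s'$, omitting $\alpha_{s'}$. The result lies in $\Sigma$ and makes an angle of $120^\circ$ with $\alpha_{s'}$. Again~\eqref{angles} fails.

\emph{Types $E_6$, $E_7$, $E_8$ with $S\setminus J=\{s\}$.} By \cite[Lemma~1]{abs}, $\Sigma$ consists of all roots whose $\alpha_s$-coefficient is~$1$. The node $s$ is the middle node of a subdiagram $A_3$, or the first node of a subdiagram $D_k$. Hence $90^\circ$ occurs. If some root has $\alpha_s$-coefficient~$2$, then one of least height is $\alpha_s+\beta$ with $\beta\in\Sigma$, and $120^\circ$ occurs as well. So $\alpha_s$ has coefficient~$1$ in the highest root. Therefore $\Gamma$ is $E_{6,1}(q)$, which has diameter~$2$, or $E_{7,7}(q)$.

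\emph{Type $F_4$.} Number the nodes $1,2,3,4$ in order. Up to the symmetry of the Coxeter diagram, $S\setminus J$ is $\{1\}$, $\{2\}$, $\{1,4\}$ or $\{2,3\}$. In the first case $\Sigma=\{e_i\pm e_k\mid i\leq 2<k\leq4\}$. In the second, a subdiagram $B_3$ shows that $\Sigma$ contains $\{e_i\pm e_3\mid i\leq2\}$. Both sets contain the angles $90^\circ$ and $120^\circ$. In the third case $\alpha_4$ makes an angle of $90^\circ$ with $\alpha_1$, and of $135^\circ$ with $\alpha_1+\alpha_2+\sqrt2\alpha_3\in\Sigma$. In the last case $|W_J|=4$, so $\rk(G)\geq1152/(16\cdot2)=36$. But the longest element of $W$ has length $24$, so $\Gamma$ has diameter at most $24$. This contradicts distance-transitivity.
\end{proof}

\section{Double cosets in groups of bounded Lie rank}\label{bdsec}

Let $\GG$ be a simple adjoint algebraic group over $\overline{\mathbb F}_p$. The first lemma uses a closed-orbit argument of the kind found in Brundan's work on dense double cosets~\cite{brundan}.

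\begin{lemma}\label{nodense}
If $K$ is a proper, closed, connected, reductive subgroup of $\GG$, then $\dim KgK<\dim\GG$ for all $g\in\GG$.
\end{lemma}

\begin{proof}
Suppose not. Then $K$ has a dense orbit on $\GG/K$, which is an affine variety~\cite{rich}. So all $K$-invariant regular functions on $\GG/K$ are constant. The invariants of a reductive group separate closed orbits~\cite{haboush}. Hence the base point is the only closed $K$-orbit.

Let $Z$ be a maximal torus of $K$, and let $ZU$ be a Borel subgroup of $K$ with unipotent radical $U$. If $x\in N_\GG(Z)$, then $Z$ fixes the point $xK$. The $ZU$-orbit of this point is thus an orbit of a unipotent group on an affine variety, and so it is closed. As $K/ZU$ is complete, the $K$-orbit of $xK$ is also closed. Therefore $x\in K$.

We have shown that $N_\GG(Z)\leq K$. Hence $Z$ is a maximal torus of $\GG$, and $K$ has the same Weyl group as $\GG$. The number of reflections in the Weyl group is the number of positive roots. It follows that $\dim K=\dim\GG$, a contradiction.
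\end{proof}

We use the following form of a theorem of Larsen and Pink.

\begin{theorem}[{\cite[Theorem~0.5]{lp}}]\label{lp}
For each simple root system there is a representation $\rho$ of the split adjoint group, defined over $\mathbb Z$, with the following property for all $p$. If $Y$ is a finite subgroup of $\GG$, then either
\begin{enumerate}
\item[(a)] $(\GG_\tau)'\leq Y\leq\GG_\tau$ for some Steinberg endomorphism $\tau$ of $\GG$; or
\item[(b)] in the representation $\rho$, the group $Y$ stabilises a subspace that $\GG$ does not stabilise.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{bounded}
For each $\ell$ there is a constant $c>0$ such that, if $T$ has Lie rank at most $\ell$ and the action is not parabolic, then $\rk(T)\geq c\sqrt q$.
\end{proposition}

\begin{proof}
Throughout, $c$ and $C$ denote positive constants depending only on $\ell$. We may assume that $q$ is large.

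If $T$ is a Suzuki or Ree group, then the lists of subgroups in \cite{suzuki,kleidman,malle} give $|T_\omega|\leq C|T|^{3/7}$. As $|T|^{1/7}\geq c\sqrt q$, the result follows from~\eqref{trivial}.

In all other cases $T=(\GG_\sigma)'$, where $\sigma$ is the Frobenius map of an $\mathbb F_q$-structure on $\GG$. By \cite[Lemma~3.5]{nori}, every closed, connected, $\sigma$-stable subgroup $K$ satisfies
\begin{equation}\label{points}
(q-1)^{\dim K}\leq|K_\sigma|\leq(q+1)^{\dim K}.
\end{equation}
Let $\mathcal A$ be the group of abstract automorphisms of $\GG$ generated by the inner automorphisms, the standard $p$-power Frobenius map, and the graph endomorphisms. The last include the exceptional isogenies in types $B_2$, $F_4$ and $G_2$. Every automorphism of $T$ is induced by an element of $\mathcal A$. Also, for a Steinberg endomorphism $\tau$, the centraliser of $O^{p'}(\GG_\tau)$ in $\mathcal A$ is $\langle\tau\rangle$. For these facts see \cite[Section~2.5]{gls}. We apply Theorem~\ref{lp} to $T_\omega$.

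Suppose first that case~(a) holds. Let $q_0$ be the common absolute value of the eigenvalues of $\tau$ on the character group of a $\tau$-stable maximal torus $Z$. If $q_0\leq q^{1/3}$, then $|T_\omega|\leq C|T|^{1/3}$, and~\eqref{trivial} suffices. Otherwise $q_0$ is large, so $(\GG_\tau)'=O^{p'}(\GG_\tau)$. Since $\sigma$ centralises this group, $\sigma=\tau^e$, where $q=q_0^e$ and so $e\leq2$. As $T_\omega\neq T$, we have $e=2$.

As in Gow~\cite{gow}, consider the map $g\mapsto g^{-1}\tau(g)$. Since $\tau$ centralises $T_\omega$, the $\GG$-conjugacy class of $g^{-1}\tau(g)$ depends only on $T_\omega gT_\omega$. On $Z\cap T$ the map is a homomorphism into $Z$, with kernel contained in $Z_\tau$. Its image therefore has order at least
\[
\frac{|Z_\sigma|}{|\GG_\sigma:T|\,|Z_\tau|}
\geq\frac1{\ell+1}\left(\frac{q-1}{q_0+1}\right)^{\dim Z}
\geq\frac{\sqrt q-1}{\ell+1}.
\]
A conjugacy class of $\GG$ meets $Z$ in at most one orbit of the Weyl group. Hence $\rk(T)\geq c\sqrt q$.

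Suppose now that case~(b) holds. Let $\mathcal C$ be the set of all $\mathcal A$-images of stabilisers of subspaces in $\rho$. Let $M$ be the intersection of the members of $\mathcal C$ that contain $T_\omega$. Then $M$ is a proper closed subgroup of $\GG$. It is invariant under every element of $\mathcal A$ that normalises $T_\omega$. These elements include $\sigma$, and they induce all of $H$ on $T$.

We claim that $|M:M^\circ|\leq C$. The inner automorphisms and the $p$-power map permute the subspace stabilisers. They generate a normal subgroup of index at most~$6$ in $\mathcal A$, with coset representatives given by a fixed set of graph endomorphisms $\gamma$. So $M$ is defined in $\GG$ by linear equations in the matrix entries of the representations $\rho\circ\gamma$. These equations have degree bounded independently of $p$, and the claim follows from B\'ezout's theorem.

Put $K=M^\circ$, and suppose that its unipotent radical is non-trivial. The Borel--Tits construction~\cite{bt} then gives a proper parabolic subgroup $\mathbf P$ of $\GG$, invariant under all elements of $\mathcal A$ that preserve $M$. Thus $\mathbf P\cap T$ is a proper parabolic subgroup of $T$ normalised by $H$. It is not normal in $G$, so it lies in $H$ by the maximality of $H$. This is impossible, because the action is not parabolic. Hence $K$ is reductive.

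By Lemma~\ref{nodense}, $\dim(K\cap K^g)\geq2\dim K-\dim\GG+1$ for all $g$. For $g\in T$, the inequalities~\eqref{points} now give
\[
|K_\sigma gK_\sigma|=\frac{|K_\sigma|^2}{|(K\cap K^g)_\sigma|}\leq Cq^{\dim\GG-1}.
\]
Each double coset of $T_\omega$ in $T$ is covered by at most $|M:K|^2$ sets of this form. As $|T|\geq cq^{\dim\GG}$, we conclude that $\rk(T)\geq cq$.
\end{proof}

\section{Double cosets in classical groups of large dimension}\label{largesec}

In this section and the next, $T$ is a symplectic, unitary or orthogonal group. Its natural module $V$ has dimension $n$ over a field $F$, where $|F|=q^2$ in the unitary case and $|F|=q$ otherwise. We assume that $n\geq n_0$, for a sufficiently large absolute constant $n_0$.

Odd-dimensional orthogonal groups in characteristic~$2$ are regarded as symplectic. Thus the associated sesquilinear form $(\ ,\ )$ on $V$ is non-degenerate. Let $X$ be $\Sp(V)$, $\mathsf{SU}(V)$ or $\Omega(V)$, as appropriate, and let $Y$ be the preimage of $T_\omega$ in $X$. The elements of $G$ are induced by semisimilarities of $V$.

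\begin{lemma}\label{list}
If the action is not parabolic, then either $|T_\omega|\leq|T|^{2/5}$ or one of the following holds.
\begin{enumerate}
\item[(a)] $T$ is symplectic, $q$ is even, and $\Omega$ is the set of quadratic forms of one type that polarise to $(\ ,\ )$.
\item[(b)] $\Omega$ is an $X$-orbit of $r$-spaces, where $r\leq n/2$. These are non-degenerate, or else $T$ is orthogonal, $q$ is even, and they are non-singular $1$-spaces.
\item[(c)] $Y$ preserves a decomposition $V=V_1\oplus V_2$ into spaces of dimension $n/2$. These are either both totally singular, or non-degenerate and mutually orthogonal.
\item[(d)] $Y$ normalises a quadratic extension $F_2$ of $F$ in $\operatorname{End}_F(V)$. The form on $V$ is derived from a non-degenerate classical form on the $F_2$-space $V$, whose totally singular subspaces remain totally singular over $F$.
\item[(e)] $V=V_0\otimes_{F_0}F$, where $|F:F_0|=2$, and $Y\leq F^*\mathsf{GL}(V_0)$. A scalar multiple of the form on $V$ restricts to a non-degenerate classical form on the $F_0$-space $V_0$.
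\end{enumerate}
\end{lemma}

\begin{proof}
We use Aschbacher's theorem~\cite{asch}, with the description of the geometric classes $\mathcal C_1,\ldots,\mathcal C_8$ in \cite[Chapter~4]{kl}. Class $\mathcal C_8$ gives~(a), and the non-parabolic members of $\mathcal C_1$ give~(b). Cases (c), (d) and (e) are the members of $\mathcal C_2$, $\mathcal C_3$ and $\mathcal C_5$ for which the number of summands, or the degree of the field extension, is~$2$.

The orders listed in~\cite{kl} show that all other geometric subgroups satisfy $|T_\omega|\leq|T|^{1/3+o(1)}$ as $n\to\infty$, uniformly in $q$. If $H$ is not geometric, then $|T_\omega|\leq\max\{q^{6n},(n+2)!\}$ by~\cite{liebeck}.
\end{proof}

To separate double cosets we use eigenvalues of products of conjugates. Products of conjugate involutions were used to study distance-transitive graphs by van Bon~\cite{vbinv}.

\begin{proposition}\label{large}
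Suppose that the action is not parabolic. Then $\rk(G)\geq q^{n/70}$, unless case~\textup{(a)} of Lemma~\textup{\ref{list}} holds, or case~\textup{(b)} holds with $r<n/10$.
\end{proposition}

\begin{proof}
We have $|\Out T|\leq2n\log q$. By~\eqref{trivial}, it suffices to show that $\rk(T)\geq q^{n/60}$. This follows from~\eqref{trivial} if $|T_\omega|\leq|T|^{2/5}$. So assume that one of (c), (d), (e) holds, or that (b) holds with $r\geq n/10$. In case~(b), let $V_1$ be the subspace $\omega$, and let $V_2=V_1^\perp$.

Define a map $\theta\colon V\to V$ as follows. In cases (b) and (c), it is the projection onto $V_1$ along $V_2$. In case (d), it is multiplication by an element of $F_2\setminus F$. In case (e), it is the semilinear involution fixing $V_0$ pointwise.

The set $\Theta$ of $Y$-conjugates of $\theta$ has at most two members in the first three cases. In the last case it lies in $F^*\theta$. Thus $|\Theta|\leq|F|$. For $g\in X$, let $\Lambda(g)$ be the set of all eigenvalues in $\overline F$ of the $F$-linear maps $\theta_1\theta_2^{\,g}$, where $\theta_1,\theta_2\in\Theta$. Then $\Lambda(g)$ depends only on $YgY$, and $|\Lambda(g)|\leq nq^4$. Hence
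\begin{equation}\label{eigen}
\rk(T)\geq\frac1{nq^4}\Bigl|\bigcup_{g\in X}\Lambda(g)\Bigr|.
\end{equation}

Let $j$ be the largest odd integer not exceeding $n/25$, and let $L$ be the extension of $F$ of degree $j$. We construct a $\theta$-invariant, totally singular subspace $E$ of dimension $2j$. Recall that a non-degenerate space of dimension $m$ has Witt index at least $m/2-1$.
\begin{itemize}
\item In cases (b) and (c), take $E=E_1\oplus E_2$. Here $E_i$ is a totally singular $j$-subspace of $V_i$, and $E_2\leq E_1^\perp$.
\item In case (d), take a totally singular $F_2$-subspace of $F_2$-dimension $j$.
\item In case (e), take the $F$-span of a totally singular $2j$-subspace of $V_0$.
\end{itemize}
Every element of $\SL(E)$ is induced by an element of $X$. So, after identifying $E$ with $L^2$, we may prescribe the restriction of $g$ to be any element of $\SL_2(L)$. An eigenvalue of an $L$-linear map of $L^2$ is also an eigenvalue of the underlying $F$-linear map.

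In cases (b), (c) and (d), the $F[\theta]$-module $E$ is a sum of $j$ copies of a $2$-dimensional module on which $\theta$ is not scalar. We may therefore choose the identification so that $\theta$ acts on $L^2$ as a matrix over $F$ with lower left entry $b\neq0$. If $g$ acts as $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, where $x\in L$, then on $L^2$ we have
\[
\tr(\theta\theta^g)=\tr(\theta^2)-b^2x^2,
\qquad
\det(\theta\theta^g)=\det(\theta)^2.
\]
The trace takes at least $|L|/2$ values. The determinant is fixed, so a non-zero eigenvalue determines the trace. Thus at least $|L|/2-1$ eigenvalues occur.

In case (e), let $L_0$ be the extension of $F_0$ of degree $j$. As $j$ is odd, $L=L_0\otimes_{F_0}F$. We may choose the identification so that $\theta$ applies the involution $x\mapsto\bar x$ of $L/L_0$ to both coordinates. If $g$ acts as $\operatorname{diag}(x,x^{-1})$, then $x/\bar x$ is an eigenvalue of $\theta\theta^g$. This gives $|L_0|+1$ eigenvalues.

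In every case the union in~\eqref{eigen} has at least $q^{j/2}$ elements. Therefore $\rk(T)\geq q^{n/50-5}/n\geq q^{n/60}$.
\end{proof}

\section{Actions on quadratic forms and on small subspaces}\label{subsec}

The actions left by Proposition~\ref{large} can have small rank, and we treat them by a local argument. The \emph{norm} of a vector $x$ means $Q(x)$ in the orthogonal case, where $Q$ is the quadratic form, and $(x,x)$ otherwise. Two tuples of vectors are \emph{congruent} if their corresponding norms and inner products agree.

\begin{lemma}\label{witt}
Let $V'$ be a non-degenerate subspace of $V$ of dimension at least $2t+5$. Let $x_1,\ldots,x_t\in V'$ be linearly independent.
\begin{enumerate}
\item[(i)] Every linearly independent tuple in $V'$ that is congruent to $(x_1,\ldots,x_t)$ is its image under an element of $X$ fixing $V'^\perp$ pointwise.
\item[(ii)] Given $\mu_1,\ldots,\mu_t\in F$ and $w\in V$, there is $z\in V'\setminus\langle x_1,\ldots,x_t\rangle$ with the same norm as $w$ and with $(x_i,z)=\mu_i$ for all $i$.
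\end{enumerate}
\end{lemma}

\begin{proof}
The $x_i$ lie in a non-degenerate subspace $Z$ of $V'$ of dimension at most $2t$. The space $Z'=Z^\perp\cap V'$ has dimension at least~$5$.

For (i), Witt's lemma provides an isometry of $V'$. We can move it into $X$ by composing it with a suitable isometry of $Z'$. For (ii), choose a vector of $Z$ with the required inner products. Then add a non-zero vector of the appropriate norm from a hyperbolic plane in $Z'$.
\end{proof}

\begin{lemma}\label{points2}
Suppose that case~\textup{(a)} of Lemma~\textup{\ref{list}} holds, or that case~\textup{(b)} holds with $r=1$. Then every $G$-invariant graph on $\Omega$ has diameter at most $2$.
\end{lemma}

\begin{proof}
Consider case~(b) first. By Lemma~\ref{witt}(i), the vertices are the $1$-spaces spanned by the vectors of some fixed norm. We use only spanning vectors of this norm. Let $\{\langle u\rangle,\langle w\rangle\}$ be an edge, and let $\langle x\rangle$ and $\langle y\rangle$ be distinct vertices. Lemma~\ref{witt}(ii) gives a third vertex $\langle z\rangle$ with $(x,z)=(y,z)=(u,w)$. By Lemma~\ref{witt}(i), it is adjacent to both.

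In case~(a), fix $Q\in\Omega$. The quadratic forms polarising to $(\ ,\ )$ are the forms $Q_y=Q+(\,\cdot\,,y)^2$, for $y\in V$. By the Arf invariant, $Q_y\in\Omega$ if and only if $Q(y)=t^2+t$ for some $t\in F$.

Give a pair $(Q',\,Q'+(\,\cdot\,,w)^2)$ of distinct vertices the label $Q'(w)$. By Witt's lemma, pairs with the same label lie in the same $T$-orbital. Let $\mu$ be the label of an edge. Let $Q_y\neq Q$ be a vertex, with $Q(y)=t^2+t$. Apply Lemma~\ref{witt}(ii) to the orthogonal space $(V,Q)$ to obtain $z\notin\langle y\rangle$ with $Q(z)=\mu$ and $(y,z)=t$. Then $Q_z$ is a vertex adjacent to $Q$. The label of $(Q_y,Q_z)$ is
\[
Q_y(y+z)=Q(y)+Q(z)+t+t^2=\mu,
\]
so $Q_z$ is also adjacent to $Q_y$.
\end{proof}

\begin{proposition}\label{subspaces}
Suppose that case~\textup{(b)} of Lemma~\textup{\ref{list}} holds with $2\leq r<n/10$. Then $G$ is not $2$-distance-transitive on any graph with vertex set $\Omega$.
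\end{proposition}

\begin{proof}
Suppose that $\Gamma$ is such a graph. For vertices $W$ and $W'$, put
\[
\delta(W,W')=r-\dim(W\cap W'),
\]
and let $\pi(W,W')$ be the rank of the pairing $W\times W'\to F$ induced by the form. Both functions are constant on $G$-orbitals. Hence
\begin{equation}\label{two}
\text{the pair $(\delta,\pi)$ takes at most two values on $\Gamma_1\cup\Gamma_2$.}
\end{equation}

Let $U=\omega$, and let $W$ be a neighbour of $U$. Put $I=U\cap W$ and $j=\delta(U,W)$. Then
\[
W=I\oplus\langle a_1+w_1,\ldots,a_j+w_j\rangle,
\]
where the $a_i$ lie in $U$, and the $w_i$ are linearly independent vectors of $U^\perp$. For $h\in H$, the neighbour $W^h$ of $U$ has a similar expression
\[
I^h\oplus\langle a_1'+w_1',\ldots,a_j'+w_j'\rangle.
\]
Note that $\dim U^\perp\geq4r+5$. By Lemma~\ref{witt}(i), we obtain another neighbour of $U$ if we replace $(w_1',\ldots,w_j')$ by any congruent, linearly independent tuple in $U^\perp$.

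By repeated use of Lemma~\ref{witt}(ii), we can choose the new tuple so that the $2j$ vectors $w_i,w_k'$ are linearly independent, and so that the inner products $(w_i,w_k')$ form any prescribed $j\times j$ matrix $M$. Write $W(h,M)$ for a neighbour of $U$ obtained in this way. Projecting onto $U^\perp$ shows that
\begin{equation}\label{meet}
W\cap W(h,M)=I\cap I^h.
\end{equation}
In particular $W(h,M)\neq W$, and so $(W,W(h,M))\in\Gamma_1\cup\Gamma_2$.

If $I=0$, then the pairing between $W$ and $W(1,M)$ has an arbitrary $r\times r$ matrix. Then $\pi$ takes $r+1\geq3$ values, contrary to~\eqref{two}. Thus $I\neq0$.

Next we show that $H$ does not stabilise $I$. If it did then, by arc-transitivity, each vertex would meet all its neighbours in the same subspace. As $\Gamma$ is connected, $I$ would be the intersection of all the vertices. This is impossible, since $X$ is irreducible on $V$. By~\eqref{meet}, it follows that $\delta$ takes a value greater than $j$ on $\Gamma_1\cup\Gamma_2$.

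The function $\delta$ also takes each value $i\in\{1,\ldots,j\}$ there. To see this, take $h=1$ and keep $w_{i+1},\ldots,w_j$. Use Lemma~\ref{witt} to replace only $w_1,\ldots,w_i$, by vectors that are linearly independent modulo $\langle w_1,\ldots,w_j\rangle$. Now~\eqref{two} forces $j=1$. Moreover, $\delta$ takes different values on $\Gamma_1$ and $\Gamma_2$. Therefore
\begin{equation}\label{determines}
\text{on $\Gamma_1\cup\Gamma_2$, the value of $\delta$ determines the value of $\pi$.}
\end{equation}

As $j=1$, we have $I=U\cap b^\perp$ for some non-zero $b\in U$. We claim that there is $b'\in U$ with the same norm as $b$ and with $(b,b')\neq0$. If $(b,b)\neq0$, take $b'=b$. If $b$ has norm zero, complete it to a hyperbolic pair.

In the remaining case $V$ is orthogonal, $q$ is even and $Q(b)\neq0$. Every element of $F$ is a square, so a suitable multiple of any non-singular vector in $U\setminus I$ will do. Suppose that there is no such vector, and choose $e\in U$ with $(b,e)=1$. For all $x\in I$ we have
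\[
0=Q(e+x)=Q(x)+(e,x).
\]
So $Q$ is additive on $I$, and the hyperplane $I$ of $U$ is totally isotropic. Then $r=2$, and $I=\langle b\rangle$ is the only non-singular $1$-space in $U$. Hence $H$ stabilises $I$, which we have excluded. This proves the claim.

By Witt's lemma, some isometry of $U$ maps $b$ to $b'$. It extends to an element of $X$, because we may choose its action on $U^\perp$. Let $h$ be the image of this element in $H$, so that $I^h=U\cap b'^\perp$. Since $(b,b')\neq0$, the pairing $I\times I^h\to F$ is non-degenerate.

Now $M$ is a single scalar. Take bases of $W$ and $W(h,M)$ by adjoining $a_1+w_1$ and $a_1'+w_1'$ to bases of $I$ and $I^h$. In the matrix of the pairing, only the last diagonal entry depends on $M$, and its cofactor is non-zero. So the determinant is zero for one value of $M$, and non-zero for the others. Thus $\pi(W,W(h,M))$ depends on $M$, while by~\eqref{meet} the value of $\delta$ does not. This contradicts~\eqref{determines}.
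\end{proof}

\section{The proofs of Theorems~\ref{main} and~\ref{thA}}\label{proofsec}

\begin{proof}[The proof of Theorem~\textup{\ref{main}}]
(i) Suppose that the action is not parabolic.

Assume first that $T$ is classical of dimension $n\geq n_0$. Then $v\leq|T|\leq q^{n^2}$, so $\sqrt{\log v}\leq n\log q$. By~\eqref{small}, $\rk(G)\leq q^{n/100}$. Proposition~\ref{large} shows that case~(a) of Lemma~\ref{list} holds, or that case~(b) holds with $r<n/10$. These possibilities are excluded by Lemma~\ref{points2} and Proposition~\ref{subspaces}.

Otherwise the Lie rank of $T$ is bounded by an absolute constant. Then $\log v$ and $|\Out T|$ are both $O(\log q)$. By Proposition~\ref{bounded}, together with~\eqref{trivial} and~\eqref{small}, there are absolute constants $c,C>0$ such that
\[
\frac{c\sqrt q}{\log q}\leq\rk(G)\leq2^{C\sqrt{\log q}}.
\]
This bounds $q$, and hence $v$. We choose $N_0$ to exceed this bound.

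(ii) This follows from part~(i) and Proposition~\ref{collinear}.

(iii) This follows from part~(i) and Proposition~\ref{parlist}.
\end{proof}

\begin{proof}[The proof of Theorem~\textup{\ref{thA}}]
Let $\Gamma$ be a primitive distance-transitive graph of diameter $d\geq3$ on $v$ vertices, and let $G=\Aut\Gamma$. If $\Gamma$ has valency~$2$, then part~(i) holds. So assume that the valency is at least~$3$.

The sporadic groups give only finitely many graphs. By Theorem~\ref{reduction}, we may therefore assume that $G$ is almost simple, with a socle of Lie type that is not linear. By Theorem~\ref{diam},
\[
\rk(G)=d+1\leq5\log v+1.
\]
So~\eqref{small} holds when $v$ is large, and Theorem~\ref{main}(iii) completes the proof.
\end{proof}

We finish by returning to Cartesian decompositions. A distance-transitive group with a simple plinth may preserve one. For instance, $\Aut\mathsf A_6$ acts primitively and distance-transitively on the Sylvester graph, which has diameter~$3$. It preserves a $6\times6$ grid on the $36$ vertices. Only finitely many graphs behave in this way.

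\begin{corollary}
Let $G$ be a vertex-primitive, distance-transitive group on a graph $\Gamma$ of diameter at least $3$. Suppose that $G$ has a non-abelian minimal normal subgroup, and preserves a Cartesian decomposition of the vertex set of index at least $2$. Then, with finitely many exceptions, $\Gamma$ is a Hamming graph.
\end{corollary}

\begin{proof}
By Theorem~\ref{reduction}(a), we may assume that $G$ is almost simple, with socle $T$. As $G$ is primitive, it is transitive on the partitions in the decomposition \cite[Proposition~3.2]{intrans}. By \cite[Theorem~2.3]{intrans} (see also~\cite{recog}), one of the following holds:
\begin{itemize}
\item $T$ is $\mathsf A_6$ or $\mathsf M_{12}$;
\item $T=\mathsf P\Omega_8^+(q)$ and $T_\omega\leq\Omega_7(q)$;
\item $T=\Sp_4(q)$, with $q$ even, and $T_\omega\leq\Sp_2(q^2).2$.
\end{itemize}
In the last two cases the action is not parabolic. Theorems~\ref{diam} and~\ref{main}(i) then bound the number of vertices.
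\end{proof}

\end{document}
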